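# Fictitious Fluid Approach and the Exact Critical Exponent of Permeability in a 2D Random Array of Disks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Stokes flow through a hexagonal array of fixed disks with independent random radii, near the threshold at which chains of touching disks seal the medium. We prove two statements: (i) at distance $\varepsilon$ from the threshold, the permeability lies between two constant multiples of $\varepsilon^{5/2}$; (ii) the electrical conductivity of the same pore space is comparable to that of ordinary lattice percolation, and vanishes strictly more slowly. This establishes, for such arrays, the failure of universality predicted by Halperin, Feng and Sen in 1985.

A fictitious fluid, confined to the gaps between neighbors, reduces the problem to a network with a power-law distribution of conductances. For site networks on the triangular lattice whose conductances have density of order $g^{-\alpha}$, we prove Straley's conjectured exponent $1/(1-\alpha)$ for all $7/16<\alpha<1$. Stokes flow corresponds to $\alpha=3/5$.

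## 1. Introduction

Porous materials often lose their permeability while much of their pore volume remains. Cementation of sandstone, sintering of powders and clogging of filters all end this way: throats close one after another until the pores no longer percolate. The transport coefficients are expected to vanish like powers of the distance $\varepsilon$ to this threshold. The problem is to find the exponents.

We consider a two-dimensional (2D) model in which the solid consists of disks centered on a triangular lattice. A fraction $1/2-\varepsilon$ of the disks have the maximal radius, and two such neighbors touch. The other disks are smaller, possibly by very little. The main quantity of interest is the Darcy permeability $K$.

For a lattice of equal resistors, the conductivity exponent $t_0$ is believed to depend only on the dimension. Its numerical value in 2D is about $1.31$ [12]. Kogut and Straley [19] observed that the exponent should change when small conductances $g$ occur with density $g^{-\alpha}$. Straley [29] proposed a formula which in 2D reads
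$$
t=\max\Big(t_0,\ \frac1{1-\alpha}\Big).\tag{1.1}
$$
It was supported by a hierarchical model [20] and by renormalized field theory [28].

Halperin, Feng and Sen [13, 10] found that such singular distributions arise from the geometry of continuum media. Between circular obstacles, a gap of width $\delta$ has electrical conductance of order $\delta^{1/2}$ and hydraulic conductance of order $\delta^{5/2}$ [14, 15]. They predicted that in 2D the conductivity keeps the lattice exponent and the permeability does not. Formula (1.1) then gives the permeability exponent $5/2$.

These arguments are heuristic. They treat the flow as passing through isolated links whose narrowest throats carry the resistance. A proof must control all the other throats, on every scale of a fractal cluster. Rigorous work near the threshold has given power bounds and exponent inequalities [16, 4]. To our knowledge, it has not determined the permeability exponent of a percolating Stokes medium, or the exponent in (1.1) for any $\alpha$ on a planar lattice.

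Our starting point is the *fictitious fluid approach* of Berlyand, Gorb and Novikov [2], which followed the scalar network approximation of Berlyand and Kolpakov [3]. In [2] the fluid is kept only in the necks between neighboring disks. Each remaining pocket is replaced by a zero-flux condition, and the fluxes through the necks, called *permeation constants*, become discrete unknowns. That work concerns the dissipation rate of a finite suspension in which all gaps are of one small order. Here the array is infinite and random, and the gaps range from zero to the size of the disks.

The proof has two steps. In step 1 we compare the fluid with the network of permeation constants, uniformly in all the gaps. In step 2 we find the order of the dissipation in that network. The lower bound comes from planar self-duality. For the upper bound we build circuits that avoid narrow throats at all scales simultaneously. The result is
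$$
c\,\varepsilon^{5/2}\le K\le C\,\varepsilon^{5/2},
$$
with no logarithmic or subpolynomial loss.

The results have two limits. The disks in [13] have Poisson centers and may overlap. We do not treat that model, because we use arm exponents of the triangular lattice. Also, we prove (1.1) for $\alpha>7/16$, which includes Stokes flow, and not for $0\le\alpha\le7/16$.

Section 2 formulates the problem and states the results. Section 3 gives examples and open problems. Section 4 treats the fictitious fluid and Section 5 the network. The two constructions of trial fields are in Section 6, and Section 7 concludes. Two auxiliary facts are proved in the Appendices.

## 2. Formulation of the Problem and Main Results

### 2.1. The array and its effective coefficients

Label the sites of the triangular lattice by $x=(x_1,x_2)\in\mathbb Z^2$, placed at $X_x=x_1(2,0)+x_2(1,\sqrt3)$. Write $x\sim y$ if $|X_x-X_y|=2$. Let $D_x$ be the closed disk with center $X_x$ and radius $1-\delta_x$, where the $\delta_x\in[0,3/4]$ are independent and identically distributed. The gap between neighbors is $\delta_{xy}=\delta_x+\delta_y$. We assume that, for some $0<\varepsilon\le1/4$ and $A\ge1$,
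$$
\mathbb P(\delta_x=0)=\tfrac12-\varepsilon,\qquad A^{-1}t\le\mathbb P(0<\delta_x\le t)\le At\quad\text{for }0<t\le1/A.\tag{2.1}
$$

A random field is *stationary* if it is a function of the array that commutes with lattice translations. The bracket $\langle\cdot\rangle$ denotes the expected average over one lattice cell. For a unit vector $e$, let $V$ be the class of stationary vector fields $u$ on $\mathbb R^2$ with
$$
\operatorname{div}u=0,\qquad u=0\text{ on every }D_x,\qquad\langle|u|^2\rangle<\infty,\qquad\langle u\rangle=e.
$$
The permeability $K$ and the conductivity $\sigma$ of the pore space are defined by the usual minimum dissipation principles (see [23, 1] for $K$):
$$
K^{-1}=\inf_{u\in V\cap H^1_{\rm loc}}\langle|\nabla u|^2\rangle,\qquad\sigma^{-1}=\inf_{u\in V}\langle|u|^2\rangle .\tag{2.2}
$$
Both infima are quadratic forms in $e$ that are invariant under rotation by $\pi/3$. Hence they do not depend on the direction of $e$.

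The conductivity of a stationary network is defined in the same way. Its inverse is the infimum of the mean dissipation over stationary, square integrable currents of unit mean that obey Kirchhoff's node law. Let $\sigma_0(\varepsilon)$ be the conductivity of the triangular lattice when sites are open independently with probability $1/2+\varepsilon$ and open neighbors are joined by unit resistors.

We write $f\asymp g$ if $cg\le f\le Cg$. Constants never depend on $\varepsilon$.

**Theorem 2.1 (Critical behavior of the array).** *Assume (2.1). Then, with constants depending only on $A$,*
$$
K\asymp\varepsilon^{5/2},\qquad\sigma\asymp\sigma_0(\varepsilon).
$$
*Moreover, $\sigma_0(\varepsilon)\ge c_b\,\varepsilon^{b}$ for every $b>16/9$.*

**Theorem 2.2 (Straley's exponent).** *Let $7/16<\alpha<1$. Let $g_x\in[0,1]$ be independent and identically distributed, with*
$$
\mathbb P(g_x>0)=\tfrac12+\varepsilon,\qquad A^{-1}t^{1-\alpha}\le\mathbb P(0<g_x\le t)\le At^{1-\alpha}\quad\text{for }0<t\le1/A.
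$$
*Give the bond $xy$ of the triangular lattice the conductance $\min(g_x,g_y)$. Then the conductivity is $\asymp\varepsilon^{1/(1-\alpha)}$, with constants depending only on $A$ and $\alpha$.*

### 2.2. The fictitious fluid and the permeation constants

For $x\sim y$, the *neck* $\Pi_{xy}$ is the region between $D_x$ and $D_y$ at distance less than $1/8$ from the segment $[X_x,X_y]$. The necks are disjoint, and their union is the fictitious fluid domain. The rest of the fluid consists of one *pocket* in each lattice triangle.

Write $u=\nabla^\perp\psi$. The stream function $\psi$ equals a constant $c_x$ on $D_x$, and the flux through $\Pi_{xy}$ is the permeation constant $\beta_{xy}=c_y-c_x$. In a pocket we retain only the condition
$$
\beta_{xy}+\beta_{yz}+\beta_{zx}=0.\tag{2.3}
$$
Conversely, every antisymmetric family satisfying (2.3) consists of the increments of some function $c$ on $\mathbb Z^2$.

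It is convenient to standardize the disorder. Let $U_x$ be independent and uniform on $[0,1]$, and put
$$
\xi_x=\big(U_x-\tfrac12+\varepsilon\big)_+ .
$$
Realize $\delta_x$ as the quantile function of its law evaluated at $U_x$. Then (2.1) gives
$$
A^{-1}\xi_x\le\delta_x\le A^2\xi_x.\tag{2.4}
$$
We allow trial fields to depend on all the $U_x$. This changes none of the infima, because conditional expectation given the array preserves the constraints and does not increase the energy.

Call a random function $c$ *admissible* if its increments are stationary and square integrable, and
$$
\mathbb E(c_x-c_0)=x_1,\qquad\beta_{xy}=0\ \text{ whenever }x\sim y\text{ and }\xi_x=\xi_y=0.
$$
For $a\ge0$, define the *discrete dissipation rate* and its infimum by
$$
\mathcal E_a(c)=\mathbb E\sum_{y\sim0,\ \xi_0+\xi_y>0}\frac{\beta_{0y}^2}{(\xi_0+\xi_y)^a},\qquad\rho_a(\varepsilon)=\inf_{c\ \rm admissible}\mathcal E_a(c).
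$$
The two steps of the proof are the following.

**Proposition 2.3 (Approximation by the network).** *Under (2.1), $K^{-1}\asymp\rho_{5/2}(\varepsilon)$ and $\sigma^{-1}\asymp\rho_{1/2}(\varepsilon)$.*

**Proposition 2.4 (Blow-up of the discrete dissipation rate).** *For every $a>0$ we have $\rho_a(\varepsilon)\ge\frac1{32}(4\varepsilon)^{-a}$. For every $a>16/9$ we have $\rho_a(\varepsilon)\le C_a\,\varepsilon^{-a}$.*

## 3. Non-universal Exponents: Examples, Discussion and Open Problems

**Example 3.1 (Growing grains).** Suppose that at time $\tau$ the disk $D_x$ has radius $\min(1,\tau+V_x)$, where the $V_x$ are independent and uniform on $[0,1/2]$. Thus each grain grows until it is inscribed in its hexagonal cell. For $5/8\le\tau<3/4$, condition (2.1) holds with $A=4$ and $\varepsilon=2(3/4-\tau)$. The porosity $\phi$ is a smooth function of $\tau$ with negative derivative on $[5/8,3/4]$. If $\phi_c$ is its value at $\tau=3/4$, then
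$$
K\asymp(\phi-\phi_c)^{5/2}.
$$

**Example 3.2 (Permeability against conductivity).** Relations of Kozeny–Carman type make $K/\sigma$ proportional to the square of the ratio of pore volume to pore surface. In our array that ratio is bounded above and below. Theorem 2.1 instead gives $K/\sigma\le C_s\varepsilon^s$ for every $s<13/18$. Such relations therefore fail by a power of $\varepsilon$.

**Example 3.3 (A continuum of exponents).** Replace the bounds in (2.1) by $\mathbb P(0<\delta_x\le t)\asymp t^s$. Then $\delta_x\asymp\xi_x^{1/s}$. The lemmas of Section 4 are deterministic, so they give $K^{-1}\asymp\rho_{5/(2s)}$. Hence $K\asymp\varepsilon^{5/(2s)}$ for all $0<s<45/32$.

The number $16/9$ is the product of the correlation length exponent $4/3$ and the dimension $4/3$ of an innermost open circuit. Reaching all $\alpha$ in (1.1) would seem to require currents spread over the whole cluster. For Poisson disks, one would need substitutes for the self-duality in Section 5 and for the exponents in Section 6.2. These questions, and the three-dimensional problem, are left open.

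## 4. The Fictitious Fluid Problem

The two lemmas of this section hold for arbitrary $\delta_x\in[0,3/4]$, with absolute constants. The index $m=1$ corresponds to conduction and $m=2$ to Stokes flow. Discarding the pockets gives a lower bound.

**Lemma 4.1.** *Let $m\in\{1,2\}$, and let $\psi\in H^m_{\rm loc}(\mathbb R^2)$ equal $c_x$ on each $D_x$. Let $x\sim y$. If $\delta_{xy}=0$, then $\beta_{xy}=0$. Otherwise*
$$
\int_{\Pi_{xy}}|\nabla^m\psi|^2\ge c\,\beta_{xy}^2\,\delta_{xy}^{\,3/2-2m}.
$$

*Proof.* Slice the neck into segments parallel to $[X_x,X_y]$, at signed distance $s$ from it. The radii are at least $1/4$, so the segment has length $H(s)\le\delta_{xy}+8s^2$.

On almost every segment $\psi$ changes by $\beta_{xy}$. The integral of its squared derivative is therefore at least $\beta_{xy}^2/H$. If $m=2$, the derivative also vanishes at both ends. The minimizer is then a cubic, and the integral of the squared second derivative is at least $12\beta_{xy}^2/H^3$.

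Finally, $\int_{|s|<1/8}(\delta_{xy}+8s^2)^{1-2m}\,ds\ge c\,\delta_{xy}^{3/2-2m}$, and this integral diverges when $\delta_{xy}=0$. $\square$

Restoring the pockets costs only a constant factor.

**Lemma 4.2.** *Let $c$ satisfy $\beta_{xy}=0$ whenever $\delta_{xy}=0$. There is $\psi\in H^2_{\rm loc}(\mathbb R^2)$, equal to $c_x$ on each $D_x$, such that for $m=1,2$*
$$
|\nabla^m\psi|^2\le\sum_{x\sim y,\ \delta_{xy}>0}\beta_{xy}^2f^{(m)}_{xy},\qquad\int f^{(m)}_{xy}\le C\,\delta_{xy}^{\,3/2-2m}.
$$
*Here $f^{(m)}_{xy}\ge0$ is supported within distance $3/2$ of $X_x$. The construction commutes with lattice translations and with adding constants to $c$.*

The proof is in Section 6.1.

*Proof of Proposition 2.3.* Suppose $\psi=c_x$ on each $D_x$, and $\nabla\psi$ is stationary and square integrable with mean $q$. The function $\mathbb E(\psi-c_0)$ has a periodic gradient, so it equals $q\cdot z$ plus a periodic function. Thus $\mathbb E(c_x-c_0)=q\cdot X_x$.

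Choose $q$ so that $q\cdot X_x=x_1$. By isotropy, prescribing this mean changes the infima in (2.2) only by the factor $|q|^2$. Lemma 4.1 turns every trial field into an admissible $c$. Lemma 4.2 turns every admissible $c$ of finite energy into a trial field. Taking expectations and using (2.4) gives both comparisons. $\square$

## 5. Discrete Network

### 5.1. The lower bound

We combine the self-duality principle of Dykhne [9] with a length–width inequality of the type used by Duffin [8] and Schramm [24].

Call $x$ *black* if $U_x\le\frac12-\varepsilon$, *white* if $U_x\ge\frac12+\varepsilon$, and *grey* otherwise. In the rhombus $P_N=\{0,\dots,N\}^2$, a *weight* is a nonnegative function supported on grey sites. It is *horizontal* if every left–right path of non-white sites has total weight at least $1$. It is *vertical* if every top–bottom path of non-black sites has total weight at least $1$.

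**Lemma 5.1.** *With probability at least $1/2$, every horizontal weight satisfies $\sum_xw_x^2\ge1$.*

*Proof.* Let $w$ be horizontal and $w'$ vertical. For non-white $x$, let $\ell(x)\in[0,\infty]$ be the least $w$-weight of a non-white path from the left side to $x$, with $x$ included. For $0<t<1$, put
$$
C_t=\{x\text{ grey}:\ \ell(x)-w_x\le t<\ell(x)\}.
$$
On any non-white left–right path, the first site with $\ell>t$ belongs to $C_t$. By the Hex lemma, the white sites together with $C_t$ contain a top–bottom path. Hence $\sum_{x\in C_t}w'_x\ge1$. Integration in $t$ gives $\sum_xw_xw'_x\ge1$.

By the Cauchy–Schwarz inequality, a horizontal and a vertical weight cannot both have squared norm less than $1$. The existence of the first and the existence of the second are thus disjoint events. They have equal probability, by the symmetry $U\mapsto1-U$ combined with $(x_1,x_2)\mapsto(x_2,x_1)$. $\square$

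*Proof of the lower bound in Proposition 2.4.* Let $c$ be admissible. For grey $x$, let $w_x$ be the largest $|\beta_{xy}|$ over non-white neighbors $y$. Set $w_x=0$ if there is no such neighbor or if $x$ is not grey. Non-white sites have $\xi\le2\varepsilon$, so
$$
\mathbb E\,w_0^2\le(4\varepsilon)^a\,\mathcal E_a(c).\tag{5.1}
$$
Since $\beta$ vanishes between black neighbors, the change of $c$ along a non-white path is at most twice the weight of the path.

Each coordinate shift is ergodic. Apply the ergodic theorem along the bottom, left and right sides of $P_N$, using stationarity for the right side. With probability tending to $1$, we get $|c_x-c_0-x_1|\le N/4$ on the left and right sides. On that event $4w/N$ is horizontal.

By Lemma 5.1, $\sum_{P_N}w_x^2\ge N^2/16$ with probability at least $1/2-o(1)$. Taking expectations and letting $N\to\infty$ gives $\mathbb E\,w_0^2\ge1/32$. Now use (5.1). $\square$

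### 5.2. The upper bound

Put $\|x\|=\max(|x_1|,|x_2|)$ and $\Lambda_n=\{x:\|x\|\le n\}$. The main estimate is the next lemma, proved in Section 6.2.

**Lemma 5.2 (Circuits of low resistance).** *Let $a>16/9$. For each $\varepsilon$ there are an integer $L\ge1$, a random radius $R$ with all moments finite, and a random circuit $\Gamma\subset\Lambda_R$ surrounding $\Lambda_L$, such that $\xi>0$ on $\Gamma$ and*
$$
\mathbb E\Big[R^2\sum_{x\in\Gamma}\xi_x^{-a}\Big]\le C_aL^2\varepsilon^{-a}.\tag{5.2}
$$

*Proof of the upper bound in Proposition 2.4.* Translate the construction to each $z\in L\mathbb Z^2$. This gives a circuit $\Gamma^z$ and a radius $R_z$. Let $O_z$ be the set of sites on or inside $\Gamma^z$. Each site belongs to at least one $O_z$, and almost surely to finitely many.

Among the $z$ with $x\in O_z$, let $z(x)$ maximize $(R_z,z_1,z_2)$ lexicographically. Define $c_x=z(x)_1$.

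Suppose $x\sim y$ and $z(x)\ne z(y)$. Label the two sites so that $z=z(x)$ is the larger in this order. Then $y\notin O_z$, so $x\in\Gamma^z$. Also
$$
|\beta_{xy}|\le R_z+R_{z(y)}+1\le3R_z.
$$
Thus $\xi_x>0$, and this edge dissipates at most $9R_z^2\xi_x^{-a}$. Each site has six neighbors, and there is one circuit for every $L^2$ sites. By (5.2), the mean dissipation per site is at most $C_a\varepsilon^{-a}$.

The field $c_x-x_1$ is stationary under $L\mathbb Z^2$. It is square integrable because $R$ has all moments. Average $c$ over the $L^2$ translates of the grid $L\mathbb Z^2$. The average is admissible, and by convexity it obeys the same energy bound. $\square$

### 5.3. Proofs of the main theorems

*Proof of Theorem 2.1.* Since $5/2>16/9$, Propositions 2.3 and 2.4 give $K\asymp\varepsilon^{5/2}$.

Since $\xi\le1$, we have $\rho_0\le2^a\rho_a$ for all $a\ge0$. Conversely, take an admissible $c$ and replace its increments by their conditional expectations given the set $\{x:\xi_x>0\}$. This does not increase $\mathcal E_0$. Given that set, each positive $\xi_x$ is uniform on $(0,\frac12+\varepsilon)$, so $\xi_x^{-1/2}$ has conditional mean at most $2\sqrt2$. Therefore $\rho_{1/2}\le2\sqrt2\,\rho_0$.

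Appendix B shows that $\rho_0\asymp1/\sigma_0$. Hence $\sigma\asymp\sigma_0$. Finally, $\rho_0\le2^b\rho_b\le C_b\varepsilon^{-b}$ for $b>16/9$. $\square$

*Proof of Theorem 2.2.* Put $a=1/(1-\alpha)>16/9$. The quantile coupling gives $g_x\asymp\xi_x^a$. By Appendix B the inverse conductivity is $\asymp\rho_a$, and Proposition 2.4 applies. $\square$

## 6. Proofs of Lemmas 4.2 and 5.2

### 6.1. Proof of Lemma 4.2

We use inverse distance interpolation, as in Shepard [25]. Fix a smooth $\zeta$ with $0\le\zeta\le1$, equal to $1$ for $|z|\le1.3$ and to $0$ for $|z|\ge1.5$. At a fluid point $z$, put
$$
h_x=\operatorname{dist}(z,D_x),\qquad v_x=\zeta(z-X_x)h_x^{-2},\qquad W=\sum_xv_x,\qquad\psi=\frac1W\sum_xc_xv_x .
$$
On $D_x$ put $\psi=c_x$.

Call a site $y$ *active* at $z$ if $|z-X_y|\le1.5$. Any two active sites are neighbors, since other pairs are at distance at least $2\sqrt3>3$. Let $x$ be an active site with the least $h_x$. Then $W\ge ch_x^{-2}$. This is clear if $|z-X_x|\le1.3$. Otherwise $h_x>0.3$, while the lattice point nearest to $z$ is within $2/\sqrt3$ of $z$ and contributes at least $3/4$ to $W$.

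For active $y$ and $i=0,1,2$, we have $|\nabla^iv_y|\le Ch_y^{-2-i}$. Consequently $|\nabla^i(1/W)|\le Ch_x^{2-i}$. Since $\psi-c_x=\sum_{y\ne x}\beta_{xy}v_y/W$, it follows that
$$
|\nabla^i(\psi-c_x)|\le C\sum_{y\ne x\ \rm active}|\beta_{xy}|\,h_x^{2-i}h_y^{-2}.\tag{6.1}
$$
Here $2h_y\ge h_x+h_y\ge\delta_{xy}$. The cases $i=0,1$ show that $\psi$ is $C^1$ across the circles, away from contact points. Near a contact point only the two touching disks are active, and $\psi$ is constant. The case $i=2$ then shows that $\psi\in H^2_{\rm loc}$.

By (6.1), we may take $f^{(m)}_{xy}=C(h_x+h_y)^{-2m}$ at the fluid points where both sites are active, and zero elsewhere. Now
$$
h_x+h_y=|z-X_x|+|z-X_y|-2+\delta_{xy}.
$$
For $t\le3$, the set where $h_x+h_y\le t$ lies within $C\sqrt t$ of the line of centers and within $t$ of $\partial D_x$. Its area is therefore at most $Ct^{3/2}$. It is empty for $t<\delta_{xy}$. Summing over dyadic $t$ gives $\int f_{xy}^{(m)}\le C\delta_{xy}^{3/2-2m}$. $\square$

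### 6.2. Proof of Lemma 5.2

**Results from percolation theory.** A site is *$u$-open* if $U_x>u$ and *$u$-closed* otherwise. The *critical coloring* is the one with $u=1/2$. Let $\mathbb A(m,n)=\Lambda_n\setminus\Lambda_m$, with radii rounded down. An *arm* is a path in this annulus from a neighbor of $\Lambda_m$ to a site of norm $n$.

In the critical coloring, let $\pi_4(m,n)$ be the probability of four arms of alternating colors. Let $\pi_3(m,n)$ be the probability of two disjoint open arms and one closed arm. Both are set equal to $1$ if $m\ge n$. Write $\pi_4(n)=\pi_4(0,n)$.

We use two groups of published results. The first combines quasi-multiplicativity [17, 22] with the arm exponents of Smirnov and Werner [26, 27]. The second is Kesten's near-critical theory [17]; see [22] for the triangular lattice.

**(P1)** For $0\le l\le m\le n$, we have $\pi_4(l,n)\asymp\pi_4(l,m)\pi_4(m,n)$. For every $\kappa>0$ and $0\le m<n$,
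$$
\pi_4(m,n)\ge c_\kappa\Big(\frac{m+1}n\Big)^{5/4+\kappa},\qquad\pi_3(m,n)\le C_\kappa\Big(\frac{m+1}n\Big)^{2/3-\kappa}.
$$

**(P2)** There is a nonincreasing, integer-valued correlation length $\mathcal L(\eta)\ge1$, for $0<\eta\le1/2$, with the following properties.

- (a) $\eta\,\mathcal L(\eta)^2\pi_4(\mathcal L(\eta))\asymp1$.
- (b) A color of density at most $\frac12-\eta$ has an arm in $\mathbb A(jm,(j+1)m)$, $j=1,2,3$, with probability at most $Ce^{-cm/\mathcal L(\eta)}$.
- (c) If $|u-\frac12|\le\eta$ and $m<n\le\mathcal L(\eta)$, the three-arm event above has probability at most $C\pi_3(m,n)$ at level $u$.

For $\eta>1/4$ we take $\mathcal L(\eta)=\mathcal L(1/4)$, which preserves these statements. We record a consequence of (P1):
$$
\pi_4(m)\le C(n/m)^{3/2}\pi_4(n)\qquad(1\le m\le n).\tag{6.2}
$$

Call $x$ *$\eta$-grey* if $|U_x-\frac12|\le\eta$. An *$\eta$-recoloring* is a coloring that agrees with the critical one outside the $\eta$-grey sites. Call $x$ *$(\eta,n)$-important* if it is $\eta$-grey and some $\eta$-recoloring has four alternating arms in $x+\mathbb A(0,n)$. This event depends only on $U$ in $x+\Lambda_n$. Appendix A shows that
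$$
\mathbb P\big(x\text{ is }(\eta,n)\text{-important}\big)\le C\eta\,\pi_4(n)\qquad(1\le n\le\mathcal L(\eta)).\tag{6.3}
$$

**Step 1. Levels and barriers.** Let $M\ge2$ be a constant, fixed in Step 4. Put
$$
\eta_k=\min\big(M^k\varepsilon/2,\ \tfrac12\big),\qquad L_k=\mathcal L(\eta_k),\qquad L=L_0,
$$
$$
u_0=\tfrac12-\eta_0,\qquad u_k=\tfrac12+\eta_k\quad(k\ge1).
$$
Let $k_*$ be the first index with $u_{k_*}=1$.

For $i\ge1$, let $r_i=8^iL$. Let $B_i$ be the event that there are three circuits around the origin:

- a $(\frac12+\eta_0)$-closed circuit $\gamma^-$ in $\mathbb A(r_i,2r_i)$;
- a $u_0$-open circuit in $\mathbb A(2r_i,3r_i)$;
- a $(\frac12+\eta_0)$-closed circuit $\gamma^+$ in $\mathbb A(3r_i,4r_i)$.

A missing circuit produces an arm of a color of density $\frac12-\eta_0$. By (P2b),
$$
\mathbb P(B_i^c)\le Ce^{-c8^i}.\tag{6.4}
$$
Let $I$ be the first $i$ for which $B_i$ occurs, and put $R=4r_I$. All moments of $R$ are finite.

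Choose $\gamma^\pm$ at scale $I$, and let $Z$ be the set of sites strictly between them. All choices are made by fixed deterministic rules. From now on, a *circuit* means a circuit in $Z$ surrounding $\gamma^-$. Planar duality says that $X\subset Z$ contains a circuit if and only if every path from $\gamma^-$ to $\gamma^+$ through $Z$ meets $X$.

Every circuit, and each of $\gamma^\pm$, has diameter greater than $2L$. It therefore contains a site at distance greater than $L$ from any given site.

**Step 2. Successive improvement of a circuit.** Let $S_k$ be the set of $u_k$-open sites in $Z$. These sets decrease with $k$, and $S_0$ contains a circuit. Put $F_0=\emptyset$. Given that $F_k\cup S_k$ contains a circuit, define $\Gamma_k$ and, if $k<k_*$, the set $F_{k+1}$ as follows.

- Consider the sites at which paths from $\gamma^-$ through $Z$ first meet $F_k\cup S_k$. By duality they contain a circuit. Call it $\Gamma_k$.
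- Let $F_{k+1}$ be a subset of $\Gamma_k\setminus S_{k+1}$, minimal under inclusion, such that $F_{k+1}\cup S_{k+1}$ contains a circuit.

By minimality, $F_k=\Gamma_k\setminus S_k$. Since $F_k\subset\Gamma_{k-1}$, induction gives
$$
\Gamma_k\setminus S_j\subset F_j\qquad(k\ge j).\tag{6.5}
$$
In particular, every $\Gamma_k$ is $u_0$-open. Two further properties hold for $k\ge1$.

**(A)** *Every site of $\Gamma_k$ has a neighbor joined to $\gamma^-$ by a $u_k$-closed path, and $\gamma^-$ is itself $u_k$-closed.*

This follows from the definition of $\Gamma_k$.

**(B)** *Every $y\in F_k$ is $(\eta_k,L)$-important.*

Indeed, $u_0<U_y\le u_k$, so $y$ is $\eta_k$-grey. By minimality and duality, a self-avoiding path from $\gamma^-$ to $\gamma^+$ meets $F_k\cup S_k$ only at $y$. Its two halves, continued along $\gamma^\pm$ if necessary, give two $u_k$-closed arms from $y$ to distance $L$. One lies inside $\Gamma_k$ and the other outside. The two directions along $\Gamma_k$ give two $u_0$-open arms between them. The four arms are disjoint, and any site on them with the wrong critical color is $\eta_k$-grey. This proves (B).

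Set $\Gamma=\Gamma_{k_*}$. If $x\in\Gamma$ and $u_{k-1}<U_x\le u_k$, then $\xi_x>\eta_{k-1}$, and $x\in F_k$ by (6.5). Hence
$$
\sum_{x\in\Gamma}\xi_x^{-a}\le\sum_{k=1}^{k_*}\eta_{k-1}^{-a}\,|F_k|.\tag{6.6}
$$

**Step 3. Local events forced by membership in $F_k$.** Let $Q\ge8$ be an even integer. For $1\le j<k_*$ and an integer $m$ with
$$
Q^6L_{j+1}\le m\le Q^{-6}L_j,\tag{6.7}
$$
let $E_j(x,m)$ be the event that at least one of the following holds:

1. there is a $u_{j+1}$-open arm in $x+\mathbb A(m,2m)$;
2. some site of $x+\mathbb A(2m,Qm/2)$ is $(\eta_j,m/2)$-important;
3. there are two disjoint $u_j$-open arms and one $u_j$-closed arm in $x+\mathbb A(2m,Qm/2)$.

This event depends only on $U$ in $x+\mathbb A(m,Qm)$.

We claim that $x\in F_k$ implies $E_j(x,m)$ for all $1\le j<k$ and all $m$ as in (6.7). Follow $\Gamma_k$ from $x$ to distance $2m$. If alternative 1 fails, this arc contains a site $y\notin S_{j+1}$. By (6.5), $y\in F_{j+1}\subset\Gamma_j$.

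The two arcs of $\Gamma_j$ issuing from $y$ contain disjoint arms in $x+\mathbb A(2m,Qm/2)$. By (A), this annulus also has a $u_j$-closed arm. If the first two arms are $u_j$-open, alternative 3 holds. Otherwise one of them contains a site of $F_j$, and (B) gives alternative 2. The claim follows.

We now estimate the three alternatives. By (P2b), the first has probability at most $Ce^{-cQ^6}$. By (6.3), (P2a) and (6.2), the second has probability at most
$$
C(Qm)^2\eta_j\pi_4(m)\le CQ^2(m/L_j)^{1/2}\le CQ^{-1}.
$$
By (P2c) and (P1), the third has probability at most $C_\kappa Q^{-2/3+\kappa}$. None of these constants depends on $M$ or $Q$.

Since $a>16/9$, we can fix $\kappa\in(0,1/10)$ with
$$
\theta:=\frac{4/3+2\kappa}{3/4-\kappa}<a.
$$
Put $\nu=2/3-2\kappa$. Fix $Q$ so large that
$$
\mathbb P(E_j(x,m))\le Q^{-\nu}\quad\text{whenever (6.7) holds}.\tag{6.8}
$$

**Step 4. Multiplying over scales.** Let $G_k(x)$ be the event that $x$ is $(\eta_k,L_k)$-important and that $E_j(x,m)$ holds for all $1\le j<k$ and all $m=Q^sL_{j+1}$, $s\in\mathbb N$, satisfying (6.7). By (B) and Step 3, $x\in F_k$ implies $G_k(x)$.

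The events defining $G_k(x)$ depend on disjoint subsets of $x+\Lambda_L$, so they are independent. The first has probability at most $CL_k^{-2}$, by (6.3) and (P2a). For each $j$ there are at least $\log_Q(L_j/L_{j+1})-12$ values of $m$. Therefore (6.8) gives
$$
\mathbb P(G_k(x))\le CL_k^{-2}\prod_{j=1}^{k-1}Q^8\Big(\frac{L_{j+1}}{L_j}\Big)^{\nu}\le CL_k^{-2}Q^{8k}\Big(\frac{L_k}{L_1}\Big)^{\nu}.
$$
By (P2a) and (P1),
$$
M^k\ge\frac{\eta_k}{\eta_0}\asymp\Big(\frac L{L_k}\Big)^2\pi_4(L_k,L)\ge c\Big(\frac L{L_k}\Big)^{3/4-\kappa}.
$$
In particular, $L/L_1\le C(M)$. Since $2-\nu=4/3+2\kappa$, we obtain
$$
L^2\,\mathbb P(G_k(x))\le C(M)\,Q^{8k}M^{k\theta}.
$$
Now fix $M$ so large that $Q^8M^{\theta-a}\le1/2$. For $k\le k_*$ we have $\eta_{k-1}=M^{k-1}\varepsilon/2$. Hence
$$
\sum_{k=1}^{k_*}\eta_{k-1}^{-a}\,\mathbb P(G_k(x))\le C_aL^{-2}\varepsilon^{-a}.\tag{6.9}
$$

**Step 5. The random radius.** On $\{I=i\}$, the set $Z$ lies in $\mathbb A(r_i,4r_i)$. For $x$ in that annulus and $i\ge2$, the box $x+\Lambda_L$ is disjoint from $\Lambda_{4r_{i-1}}$. Thus $G_k(x)$ is independent of $B_{i-1}$. Since $\{I=i\}\subset B_{i-1}^c$, (6.4) gives
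$$
\mathbb P(I=i,\ x\in F_k)\le Ce^{-c8^{i-1}}\,\mathbb P(G_k(x)).
$$
This bound also holds for $i=1$, after increasing $C$. The annulus has at most $Cr_i^2$ sites. By (6.6) and (6.9),
$$
\mathbb E\Big[R^2\sum_{x\in\Gamma}\xi_x^{-a}\Big]\le C_a\sum_{i\ge1}r_i^4\,e^{-c8^{i-1}}L^{-2}\varepsilon^{-a}\le C_aL^2\varepsilon^{-a}.\qquad\square
$$

## 7. Conclusions

For a hexagonal array of disks with random radii, we have determined the permeability near the percolation threshold up to a constant factor. Its exponent is $5/2$, the exponent of the Poiseuille conductance of a single neck. The conductivity of the same array behaves like that of lattice percolation, whose exponent is at most $16/9$.

The fictitious fluid reduces both transport problems to one network with two different powers of the gap. When that power exceeds $16/9$, the contributions of successively wider throats to the trial flow form a convergent geometric series. The throats of width about $\varepsilon$ then determine the order of the dissipation, and the value of $t_0$ is not needed.

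## Appendix A. Four Arms with Grey Sites

We prove (6.3). The induction follows an argument of Garban, Pete and Schramm [11]. Arm events involving two levels also appear in invasion percolation and critical first-passage percolation [7, 6].

Let $b(m,n)$ be the probability that some $\eta$-recoloring has four alternating arms in $\mathbb A(m,n)$. The center is grey with probability $2\eta$, independently of the annulus. It therefore suffices to show that $b(0,n)\le C\pi_4(n)$ for $n\le\mathcal L(\eta)$.

Take a recoloring with four alternating arms in $\mathbb A(m,n)$. Restore the critical colors in $\mathbb A'=\mathbb A(4m+8,n/4)$, one site at a time. If the four-arm event survives, the critical coloring has four alternating arms in $\mathbb A'$.

Otherwise, some grey $y\in\mathbb A'$ is pivotal for that event in an intermediate recoloring. Put $r=\|y\|$. In this recoloring $y$ has four alternating arms to distance $r/4$. Indeed, $y$ lies on one of the original arms. If the two halves of that arm were not separated in $y+\Lambda_{r/4}$ by two arms of the opposite color, they could be joined while avoiding $y$. The detour would stay between the two original arms of the opposite color, so $y$ would not be pivotal.

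The sets $\mathbb A(m,r/2)$, $\{y\}$, $y+\mathbb A(0,r/4)$ and $\mathbb A(2r,n)$ are disjoint. Independence gives
$$
b(m,n)\le\pi_4(4m+8,n/4)+2\eta\sum_{y\in\mathbb A'}b(m,r/2)\,b(0,r/4)\,b(2r,n).\tag{A.1}
$$

Fix $N\ge1$. We show by induction on $n-m$ that $b(m,n)\le B\pi_4(m,n)$ for $0\le m<n\le N$, provided $\eta N^2\pi_4(N)$ is small. Each annulus in the sum has width less than $n-m$. By (6.2), $\sum_{y\in\Lambda_N}\pi_4(\|y\|/4)\le CN^2\pi_4(N)$. Thus (P1) and the induction hypothesis turn (A.1) into
$$
b(m,n)\le C_1\pi_4(m,n)\big(1+B^3\eta N^2\pi_4(N)\big),
$$
with $C_1$ absolute. This also covers the initial cases, in which $\mathbb A'$ is empty. The induction closes with $B=2C_1$ whenever $\eta N^2\pi_4(N)\le B^{-3}$.

Finally, let $n\le\mathcal L(\eta)$ and $N=\lfloor\lambda n\rfloor$. By (P2a) and (6.2), $\eta N^2\pi_4(N)\le C\lambda^{1/2}$, which is at most $B^{-3}$ for a small absolute $\lambda$. If $N\ge1$, then
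$$
b(0,n)\le b(0,N)\le B\pi_4(N)\le C\pi_4(n).
$$
If $N=0$, then $n<1/\lambda$ and the bound is trivial. $\square$

## Appendix B. Comparison of the Two Networks

Let $g_x=\xi_x^a$ when $\xi_x>0$, and $g_x=0$ otherwise. We show that the triangular network with conductances $\min(g_x,g_y)$ has inverse conductivity $\asymp\rho_a$.

By (2.3), the permeation constants are exactly the currents on the honeycomb graph of pockets that obey the node law. The edge crossing $xy$ has conductance comparable to $\max(g_x,g_y)$. Thus $\rho_a$ is comparable to the inverse conductivity of this honeycomb network. We map each network into the other.

*From pockets to sites.* Send a pocket to its corner with the largest $U$. For the edge crossing $xy$, join the images of its two ends through whichever of $x,y$ has the larger $U$. This path has at most two bonds, each of conductance at least $\max(g_x,g_y)$.

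*From sites to pockets.* Send $x$ to the triangle $\{x,x+(1,0),x+(0,1)\}$. For the bond $xy$, go around $x$ to a triangle containing both sites, and then around $y$ to the image of $y$. Each edge used has conductance at least a constant times $\min(g_x,g_y)$.

In either direction, send the current of each edge along its image path. The node law is preserved. The paths have bounded length and each edge is used boundedly often, so the mean dissipation grows by at most a constant factor.

The displacement of a vertex to its image is a bounded stationary field. The change in the mean current is the mean pairing of the current with the gradient of that displacement. It vanishes by stationarity and the node law. The two inverse conductivities are therefore comparable. $\square$

## References

Estimating the length of an extremal crossing by three-arm probabilities, as in Section 6.2, goes back to [18, 21]; see also [5].

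1. A. Yu. Beliaev, S. M. Kozlov, Darcy equation for random porous media, *Comm. Pure Appl. Math.* 49 (1996).
2. L. Berlyand, Y. Gorb, A. Novikov, Fictitious fluid approach and anomalous blow-up of the dissipation rate in a 2D model of concentrated suspensions, arXiv:math/0608671 (2006).
3. L. Berlyand, A. Kolpakov, Network approximation in the limit of small interparticle distance of the effective properties of a high-contrast random dispersed composite, *Arch. Ration. Mech. Anal.* 159 (2001).
4. J. T. Chayes, L. Chayes, Bulk transport properties and exponent inequalities for random resistor and flow networks, *Comm. Math. Phys.* 105 (1986).
5. M. Damron, J. Hanson, P. Sosoe, On the chemical distance in critical percolation, *Electron. J. Probab.* 22 (2017).
6. M. Damron, W.-K. Lam, X. Wang, Asymptotics for 2D critical first passage percolation, *Ann. Probab.* 45 (2017).
7. M. Damron, A. Sapozhnikov, B. Vágvölgyi, Relations between invasion percolation and critical percolation in two dimensions, *Ann. Probab.* 37 (2009).
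8. R. J. Duffin, The extremal length of a network, *J. Math. Anal. Appl.* 5 (1962).
9. A. M. Dykhne, Conductivity of a two-dimensional two-phase system, *Sov. Phys. JETP* 32 (1971).
10. S. Feng, B. I. Halperin, P. N. Sen, Transport properties of continuum systems near the percolation threshold, *Phys. Rev. B* 35 (1987).
11. C. Garban, G. Pete, O. Schramm, The scaling limits of near-critical and dynamical percolation, *J. Eur. Math. Soc.* 20 (2018).
12. P. Grassberger, Conductivity exponent and backbone dimension in 2-d percolation, *Physica A* 262 (1999).
13. B. I. Halperin, S. Feng, P. N. Sen, Differences between lattice and continuum percolation transport exponents, *Phys. Rev. Lett.* 54 (1985).
14. J. B. Keller, Conductivity of a medium containing a dense array of perfectly conducting spheres or cylinders or nonconducting cylinders, *J. Appl. Phys.* 34 (1963).
15. J. B. Keller, Viscous flow through a grating or lattice of cylinders, *J. Fluid Mech.* 18 (1964).
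16. H. Kesten, *Percolation Theory for Mathematicians*, Birkhäuser, 1982.
17. H. Kesten, Scaling relations for 2D-percolation, *Comm. Math. Phys.* 109 (1987).
18. H. Kesten, Y. Zhang, The tortuosity of occupied crossings of a box in critical percolation, *J. Stat. Phys.* 70 (1993).
19. P. M. Kogut, J. P. Straley, Distribution-induced non-universality of the percolation conductivity exponents, *J. Phys. C* 12 (1979).
20. J. Machta, R. A. Guyer, S. M. Moore, Conductivity in percolation networks with broad distributions of resistances, *Phys. Rev. B* 33 (1986).
21. G. J. Morrow, Y. Zhang, The sizes of the pioneering, lowest crossing and pivotal sites in critical percolation on the triangular lattice, *Ann. Appl. Probab.* 15 (2005).
22. P. Nolin, Near-critical percolation in two dimensions, *Electron. J. Probab.* 13 (2008).
23. J. Rubinstein, S. Torquato, Flow in random porous media: mathematical formulation, variational principles, and rigorous bounds, *J. Fluid Mech.* 206 (1989).
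24. O. Schramm, Square tilings with prescribed combinatorics, *Israel J. Math.* 84 (1993).
25. D. Shepard, A two-dimensional interpolation function for irregularly-spaced data, *Proc. 23rd ACM National Conference* (1968).
26. S. Smirnov, Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits, *C. R. Acad. Sci. Paris* 333 (2001).
27. S. Smirnov, W. Werner, Critical exponents for two-dimensional percolation, *Math. Res. Lett.* 8 (2001).
28. O. Stenull, H.-K. Janssen, Conductivity of continuum percolating systems, *Phys. Rev. E* 64 (2001).
29. J. P. Straley, Non-universal threshold behaviour of random resistor networks with anomalous distributions of conductances, *J. Phys. C* 15 (1982).
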